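\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbf{G}_m}
\newcommand{\bmu}{\boldsymbol{\mu}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\Res}{\mathrm{Res}}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Lie}{Lie}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Gradings, triality and $R$-equivalence]{Cyclic gradings, triality and $R$-equivalence in cohomological dimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

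\begin{abstract}
Let $G$ be a semisimple simply connected group over a field $k$ of characteristic $0$ and cohomological dimension at most $2$. We prove that $G(k)/R$ is trivial if the absolute Galois group of $k$ is a pro-$p$ group, with no restriction on the type or the Tits algebras of $G$. For arbitrary $k$, we deduce that zero-cycles on a smooth compactification of $G$ are classified by their degree, and we extend this to fields of any finite dimension. We also obtain a norm principle for $R$-equivalence in trialitarian groups. It implies that $G(k)/R$ has exponent dividing $3$ in types $D_4$ and $E_7$.
\end{abstract}

\maketitle

\section{Introduction}

Gradings on a simple Lie algebra are governed by its automorphism group. For type $D_4$ over an algebraically closed field, Elduque and Kochetov \cite{EK} classified them with the help of trialitarian algebras, and compared the Brauer invariants of graded modules with Tits algebras. Over a field that is not closed, trialitarian algebras and Tits algebras become serious obstacles to understanding the group itself. In this paper we use gradings to study its rational points.

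All fields will have \emph{characteristic $0$}. We write $\Gamma_k$ for the absolute Galois group of $k$ and $\cd k$ for its cohomological dimension. The field $k$ is \emph{$p$-special} if $\Gamma_k$ is a pro-$p$ group. Reductive groups are connected, and simply connected groups are semisimple. The symbols $\Res$ and $N$ stand for Weil restriction and norm.

Let $G$ be a simply connected group over $k$ and suppose $\cd k\le 2$. Serre's Conjecture II predicts that $H^1(k,G)$ is trivial. A companion problem, studied alongside it in \cite{CGP,G19}, asks whether any two points of $G(k)$ can be joined by a rational curve, that is, whether the group $G(k)/R$ of $R$-equivalence classes is trivial. For $\mathrm{SL}_1(A)$ this is Yanchevski\u{\i}'s theorem on the vanishing of $SK_1(A)$ \cite{Ya}. For the other classical groups, see \cite{CM98,CM01,G01,G19}. Exceptional groups are treated in \cite{CGP} over fields where, among other conditions, the index of a central simple algebra equals its exponent. For isotropic groups the question is the Kneser--Tits problem, which is the subject of the recent paper \cite{Ces}. The hypothesis $\cd k\le 2$ does not bound the index of an algebra in terms of its exponent. To our knowledge, the existing results do not cover anisotropic exceptional groups whose Tits algebras have large index: $4$ or $8$ for trialitarian $D_4$, $9$ or $27$ for $E_6$, and $8$ for $E_7$.

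We prove three results, none of which restricts the Tits algebras.
\begin{itemize}
\item If $k$ is $p$-special and $\cd k\le 2$, then $G(k)/R=1$ for \emph{every} simply connected group $G$ (Theorem \ref{th:special}). The proof does not use the classification of simple groups, nor Conjecture II.
\item If $k$ is any field with $\cd k\le q+2$ and $X$ is a smooth compactification of a simply connected group, then the group of zero-cycles on $X$ with coefficients in Milnor's $K_q$ is isomorphic to $K_q(k)$ (Theorem \ref{th:cycles}). This is the counterpart for $R$-equivalence of the ``higher Conjecture II'' of Izquierdo and Lucchini Arteche. They prove that conjecture outside types $E_6$ and $E_7$ \cite{IL2}. The present theorem has no such exception.
\item If $G$ is trialitarian over an arbitrary field, then an element of $G(k)$ that becomes $R$-trivial over the cubic extension attached to $G$ has an $R$-trivial cube (Corollary \ref{cor:cubic}). If $\cd k\le 2$ and $G$ has type $D_4$ or $E_7$, then the cube of every element is $R$-trivial (Theorems \ref{th:D4} and \ref{th:E7}).
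\end{itemize}
These results fall short of a full solution. Over a general field of dimension $2$, we do not exclude $3$-torsion in types $D_4$ and $E_7$, and in types $E_6$ and $E_8$ we obtain only the statement about zero-cycles. We make no claim about Conjecture II itself.

Section \ref{s:prelim} lists the known results that we need. In Section \ref{s:special} we place any maximal torus over a $p$-special field in the neutral component of a $\ZZ_p$-grading and argue by induction. This plays the role of the passage to the centralizer of a cyclic subfield in the classical proofs that $SK_1$ vanishes. Section \ref{s:cycles} deals with zero-cycles. In Section \ref{s:triality} we construct norms of rational curves by modifying torsors on the projective line, and in Section \ref{s:E7} we reduce type $E_7$ to type $D_4$.

\section{Preliminaries}\label{s:prelim}

\subsection{$R$-equivalence}

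Let $\cO=\cO_k$ be the semilocal ring of $k[u]$ at the points $u=0$ and $u=1$. If $F/k$ is finite, then $\cO_k\otimes F=\cO_F$. For a reductive $k$-group $H$, put
\[
RH(k)=\{\gamma(1)\;|\;\gamma\in H(\cO),\ \gamma(0)=1\}.
\]
This is a normal subgroup of $H(k)$, whose elements are called \emph{$R$-trivial}. Its cosets are the $R$-equivalence classes \cite[II.1]{G97}, and the quotient is denoted by $H(k)/R$. The construction commutes with products and Weil restrictions. An element that is $R$-trivial over an algebraic extension is already $R$-trivial over a finite subextension.

Since $H$ is unirational, $RH(k)$ is Zariski dense. Hence every class meets every nonempty open subset of $H$. In particular, every class contains a regular semisimple element.

We will use two theorems on norms.
\begin{enumerate}
\item[(A)] (Endo--Miyata, Colliot-Th\'el\`ene--Sansuc \cite{CTS}) Let $D$ be a torus split by a cyclic extension of $k$. Then there is a homomorphism from a quasi-trivial torus to $D$ that is surjective on $k$-points. Equivalently, $D(k)$ is generated by the elements $N_{F/k}\chi(c)$, where $F/k$ is finite, $\chi$ is a cocharacter of $D_F$ and $c\in F^\times$.
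\item[(B)] (Gille \cite{G97}, Merkurjev \cite{Me}) If $f\colon H\to D$ is a homomorphism from a reductive group to a torus and $F/k$ is finite, then $N_{F/k}\bigl(f(RH(F))\bigr)\subset f(RH(k))$.
\end{enumerate}

\subsection{Cohomological dimension}

The following statements are taken from the work of Izquierdo and Lucchini Arteche.
\begin{enumerate}
\item[(C)] (\cite[Main Theorem]{IL1}; cf.\ \cite{G01}) If $\cd k\le 2$ and $Z$ is a torsor under a connected linear $k$-group, then $k^\times$ is generated by the norms from finite extensions $F$ with $Z(F)\neq\emptyset$.
\item[(D)] (\cite[\S 3.1]{IL2}) If $\cd k\le d$, then any countable subfield of $k$ lies in a countable subfield of dimension at most $d$.
\item[(E)] (\cite[Theorem 2]{IL2}) Let $k$ be countable and $p$-special with $\cd k=d\ge 1$, and let $a\in k^\times$. Then there is an algebraic extension $k_a$ with $\cd k_a\le d-1$ such that $a$ is a norm from every finite subextension of $k_a/k$.
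\end{enumerate}
A reductive group $H$ is the twist of a quasi-split group by a torsor under the adjoint group of the latter. So (C) shows that, if $\cd k\le 2$, then $k^\times$ is generated by the norms from finite extensions over which $H$ is quasi-split.

\subsection{The fundamental group}

If $T$ is a maximal torus of a reductive group $H$, then $\pi_1(H)$ is the quotient of the cocharacter lattice $X_*(T)$ by the coroot lattice. It is a $\Gamma_k$-module, and the Weyl group of $H$ acts trivially on it. We denote by $H^{\mathrm{sc}}$ the simply connected cover of the derived group of $H$.

\section{Cyclic gradings over $p$-special fields}\label{s:special}

\subsection{The neutral component}

Recall that a $\ZZ_p$-grading on $\Lie(G)$, where $\ZZ_p=\ZZ/p\ZZ$, is the same as a homomorphism from $\bmu_p$ to the automorphism group scheme (see \cite{EK}). Over a closed field these gradings are described by Kac coordinates (see \cite[Chapter 8]{Kac} and \cite{KY}). The next lemma rests on the fact that at most $p$ of these coordinates are nonzero.

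\begin{lemma}\label{lm:grading}
Let $k$ be $p$-special, let $G$ be an absolutely almost simple simply connected $k$-group, and let $T$ be a maximal torus of $G$. Then $T$ lies in a proper reductive subgroup $H$ such that $\Gamma_k$ acts on $\pi_1(H)$ through a group of order $1$ or $p$. The Lie algebra of $H$ is the neutral component of a $\ZZ_p$-grading on $\Lie(G)$.
\end{lemma}

\begin{proof}
Let $\Phi$ be the root system, $Q^\vee=X_*(T)$ the coroot lattice and $P^\vee$ the coweight lattice. The pro-$p$ group $\Gamma_k$ fixes a nonzero element of $P^\vee/pP^\vee$. So there is $x\in\frac1pP^\vee\setminus P^\vee$ such that $\sigma x-x\in P^\vee$ for all $\sigma\in\Gamma_k$. The class of $px$ defines a nontrivial homomorphism over $k$ from $\bmu_p$ to the image of $T$ in the adjoint group, hence a $\ZZ_p$-grading. Let $H$ be the connected centralizer of this $\bmu_p$ in $G$. It is reductive, contains $T$, and has the root system
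\[
\Phi_x=\{\alpha\in\Phi\;|\;\alpha(x)\in\ZZ\}\ne\Phi.
\]

Consider the affine roots $\alpha+n$ ($\alpha\in\Phi$, $n\in\ZZ$) as functions on $P^\vee\otimes\RR$. Choose an alcove $C$ whose closure contains $x$. Let $a_0,\ldots,a_\ell$ be the corresponding simple affine roots and $\alpha_0,\ldots,\alpha_\ell$ their linear parts. Then $\sum_i m_ia_i=1$ for certain positive integers $m_i$. The numbers $pa_i(x)$ are nonnegative integers, so the set $J=\{i\;|\;a_i(x)\ne 0\}$ has at most $p$ elements. The coroots $\alpha_i^\vee$ generate $Q^\vee$, and $\alpha_i\in\Phi_x$ for $i\notin J$. Therefore $\pi_1(H)$ is generated by the images of the $\alpha_j^\vee$ with $j\in J$.

Let $\mathcal{A}$ be the group of affine transformations that fix $x$ and permute the affine roots. Let $W_x$ be its normal subgroup generated by the reflections in the affine roots that vanish at $x$. Since $W_x$ acts simply transitively on the alcoves whose closure contains $x$, we have $\mathcal{A}=W_x\rtimes\Omega$, where $\Omega$ is the stabilizer of $C$ in $\mathcal{A}$. The linear parts of the elements of $W_x$ lie in the Weyl group of $H$, so they act trivially on $\pi_1(H)$. The group $\Omega$ permutes the $a_i$ and preserves $J$.

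For $\sigma\in\Gamma_k$, the map $v\mapsto x+\sigma(v-x)$ belongs to $\mathcal{A}$ because $x-\sigma x\in P^\vee$, and its linear part is $\sigma$. We obtain homomorphisms $\Gamma_k\to\mathcal{A}\to\Omega\to\mathrm{Sym}(J)$, and the kernel of their composition acts trivially on $\pi_1(H)$. The image is a $p$-group of permutations of at most $p$ letters, so it has order $1$ or $p$.
\end{proof}

\subsection{Reductive subgroups}

The following proposition holds whether or not $k$ is $p$-special. It is a variant of the computations of $H(k)/R$ in \cite{G97,CGP}, arranged so that no vanishing of $H^1$ is required.

\begin{proposition}\label{pr:cyclic}
Let $H$ be a reductive group over a field $k$ with $\cd k\le 2$. Suppose that $\Gamma_k$ acts on $\pi_1(H)$ through a cyclic group and that $H^{\mathrm{sc}}(k)/R=1$. Then $H(k)/R=1$.
\end{proposition}

\begin{proof}
Let $E/k$ be a cyclic extension such that $\Gamma_E$ acts trivially on $\pi_1(H)$. Let $Z$ be the radical of $H$ and let $\mu$ be the kernel of the isogeny $H^{\mathrm{sc}}\times Z\to H$. The lattice $X_*(Z)$ embeds in $\pi_1(H)$, and the character group of $\mu$ is dual to $\pi_1(H)/X_*(Z)$. Thus $Z$ and $\mu$ are split by $E$, and we can embed $\mu$ in a torus $P=(\Res_{E/k}\Gm)^n$. Put
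\[
\wt H=(H^{\mathrm{sc}}\times Z\times P)/\mu\quad\text{and}\quad D=(Z\times P)/\mu.
\]
Then $\wt H/P=H$, so $\wt H(k)\to H(k)$ is surjective by Hilbert's Theorem 90. We also have a surjection $f\colon\wt H\to D$ with kernel $H^{\mathrm{sc}}$, and the torus $D$ is split by $E$.

We claim that $f(R\wt H(k))=D(k)$. By (A), it is enough to show that this image contains each element $N_{F/k}\chi(c)$. Applying (C) over $F$, we may assume that $\wt H_F$ is quasi-split. Let $S$ be a maximal torus of a Borel subgroup of $\wt H_F$. The surjection $X_*(S)\to X_*(D)$ has the coroot lattice as its kernel. The simple coroots form a basis of this lattice permuted by $\Gamma_F$, so its $H^1$ vanishes. Hence $\chi=f\circ\lambda$ for a cocharacter $\lambda$ of $S$ defined over $F$. Since $\lambda(c)\in R\wt H(F)$, the claim follows from (B).

Consequently, $\wt H(k)=R\wt H(k)\cdot H^{\mathrm{sc}}(k)=R\wt H(k)$, and the result follows.
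\end{proof}

\begin{theorem}\label{th:special}
Let $k$ be a $p$-special field with $\cd k\le 2$. Then $G(k)/R=1$ for every simply connected $k$-group $G$.
\end{theorem}

\begin{proof}
We use induction on $\dim G$, for all such fields at once. The group $G$ is a product of Weil restrictions of absolutely almost simple groups, and finite extensions of $k$ satisfy the same hypotheses as $k$. So we may assume that $G$ is absolutely almost simple.

Any class in $G(k)/R$ contains an element $g$ of some maximal torus $T$. Let $H\supset T$ be the subgroup given by Lemma \ref{lm:grading}. As $\dim H^{\mathrm{sc}}<\dim G$, we have $H^{\mathrm{sc}}(k)/R=1$. Proposition \ref{pr:cyclic} shows that $g$ is $R$-trivial in $H$, hence in $G$.
\end{proof}

Passing to the fixed field of a Sylow pro-$p$ subgroup of $\Gamma_k$, we obtain the following.

\begin{corollary}\label{cor:local}
Let $G$ be simply connected over a field $k$ with $\cd k\le 2$. For every $g\in G(k)$ and every prime $p$, there is a finite extension $F/k$ of degree prime to $p$ such that $g\in RG(F)$.\qed
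\end{corollary}

\section{Zero-cycles}\label{s:cycles}

For a proper $k$-variety $X$ and $q\ge 0$, let $A_0(X,K_q)$ be the cokernel of the residue map
\[
\bigoplus_{\dim y=1}K_{q+1}(k(y))\longrightarrow\bigoplus_{\dim x=0}K_q(k(x)),
\]
where $K_*$ is Milnor $K$-theory. Thus $A_0(X,K_0)=\mathrm{CH}_0(X)$. The direct sum of these groups is a $K_*(k)$-module. They commute with direct limits of fields, and have restriction and corestriction maps that satisfy the projection formula \cite{Ro}. The norms from the residue fields define a map $A_0(X,K_q)\to K_q(k)$.

\begin{theorem}\label{th:cycles}
Let $k$ be a field with $\cd k\le q+2$, let $G$ be a simply connected $k$-group, and let $X$ be a smooth compactification of $G$. Then the norm map $A_0(X,K_q)\to K_q(k)$ is an isomorphism. In particular, if $\cd k\le 2$, then $\deg\colon\mathrm{CH}_0(X)\to\ZZ$ is an isomorphism.
\end{theorem}

\begin{proof}
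We first prove, by induction on $q$, that
\begin{equation}\label{eq:vanish}
\alpha\cdot([g]-[1])=0\quad\text{in }A_0(X,K_q)
\end{equation}
for all $g\in G(k)$ and $\alpha\in K_q(k)$. We may assume that $\alpha$ is a symbol and, by (D), that $k$ is countable. An element that vanishes over the fixed field of a Sylow pro-$p$ subgroup of $\Gamma_k$ is killed by an integer prime to $p$. If this happens for every $p$, the element is zero. So we may also assume that $k$ is $p$-special.

If $q=0$, then $g$ is $R$-trivial by Theorem \ref{th:special}. A rational curve joining $1$ to $g$ extends to a morphism $\PP^1\to X$, so $[g]=[1]$.

If $q>0$, write $\alpha=\{a\}\cdot\beta$. Choose an algebraic extension $k_a$ with $\cd k_a\le q+1$ such that $a$ is a norm from all its finite subextensions. We take $k_a=k$ if $\cd k\le q+1$, and use (E) otherwise. By induction, $z=\beta\cdot([g]-[1])$ vanishes over $k_a$, hence over a finite subextension $F$. Write $a=N_{F/k}(b)$. Then $\{a\}\cdot z$ is the corestriction of $\{b\}\cdot z_F=0$. This proves \eqref{eq:vanish}.

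Next, $A_0(X,K_q)$ is generated by cycles supported on $G$. Indeed, let $x\in X\setminus G$ be a closed point, with a symbol $\{\bar c_1,\ldots,\bar c_q\}$ over $k(x)$. Choose an integral curve that is regular at $x$ and meets $G$. Let $\Sigma$ be the finite set of points of its normalization that do not map to $G$. By approximation, we can lift the $\bar c_i$ to functions $c_i$ that are units on $\Sigma$, and find a uniformizer $\pi$ at $x$ that is a unit on $\Sigma\setminus\{x\}$. The residues of $\{\pi,c_1,\ldots,c_q\}$ move the given cycle into $G$.

Finally, let $x$ be a closed point of $G$ with residue field $F$, and let $\alpha\in K_q(F)$. Applying \eqref{eq:vanish} over $F$ and then corestriction, we see that the cycle $(x,\alpha)$ is equal to $N_{F/k}(\alpha)\cdot[1]$. Hence the section $\alpha\m\mapsto\alpha\cdot[1]$ of the norm map is surjective.
\end{proof}

\section{Norms of rational curves and triality}\label{s:triality}

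To pass from zero-cycles to $G(k)/R$, we need to take the norm of a rational curve defined over an extension of $k$. Its conjugates cannot simply be multiplied, because they do not commute. We will encode each of them as a modification of the trivial torsor on $\PP^1$, and carry out all these modifications at distinct points. Modifications of this kind are a standard tool, used for example in the proof of the Grothendieck--Serre conjecture \cite{FP}. The result is in the spirit of (B), but the norm takes its values in the group rather than in a commutative quotient.

\subsection{Modifications on the projective line}

For an $\cO$-algebra $B$ and $i\in\{0,1\}$, we denote by $B_i$ the fibre at $u=i$.

\begin{lemma}\label{lm:hecke}
Let $f\colon\wt G\to D$ be a homomorphism from a reductive $k$-group to a torus. Let $B$ be a finite \'etale $\cO$-algebra, $\lambda$ a cocharacter of $\wt G_B$, and $c\in B^\times$. Suppose that there is a $k$-torus $\wt T\subset\wt G$ such that, for $i=0,1$, the specialization $\lambda_i$ factors through $\wt T_{B_i}$. Then there is $h\in\wt G(\cO)$ such that
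\[
f(h)=N_{B/\cO}\bigl(f\lambda(c)\bigr)\quad\text{and}\quad h(i)=N_{B_i/k}\bigl(\lambda_i(c_i)\bigr)\quad(i=0,1),
\]
where the last norms are taken in $\wt T$.
\end{lemma}

\begin{proof}
Replace $(B,\lambda,c)$ by $(B\times B,(\lambda,\lambda),(e,e^{-1}c))$ for a general $e\in k^\times$. This does not change the norms, so we may assume that $c\ne 1$ at all geometric points of $B_0$ and $B_1$. Since $k$ is infinite, we can then find $b\in B^\times$ such that, with $a=bc$, the values of $a$ and $b$ at the geometric points of $B_i$ are pairwise distinct, for each $i$. By Nakayama's lemma, the map $\cO[s]\to B\times B$, $s\mapsto(a,b)$, is surjective. It identifies $\Spec(B\times B)$ with a divisor $\Delta\subset\PP^1_\cO$ that is \'etale over $\cO$ and disjoint from $s=0$ and $s=\infty$. The completion along $\Delta$ is $B[[s-a]]\times B[[s-b]]$.

Glue the trivial $\wt G$-torsors on $\PP^1_\cO\setminus\Delta$ and on this completion by means of the elements $\lambda(s-a)$ and $\lambda(s-b)^{-1}$ (see \cite{BL}). We obtain a $\wt G$-torsor $\cE$ over $\PP^1_\cO$. Its global sections are the elements $\varphi\in\wt G(\PP^1_\cO\setminus\Delta)$ that satisfy
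\begin{equation}\label{eq:local}
\varphi\in\lambda(s-a)\,\wt G\bigl(B[[s-a]]\bigr)\quad\text{and}\quad
\varphi\in\lambda(s-b)^{-1}\,\wt G\bigl(B[[s-b]]\bigr)
\end{equation}
along the two parts of $\Delta$. The same description holds on the fibres $u=i$.

On such a fibre, consider the $\wt T$-valued function
\[
\varphi_i(s)=N_{B_i/k}\,\lambda_i\Bigl(\frac{s-a_i}{s-b_i}\Bigr).
\]
Over an algebraic closure, it is a product of commuting factors, and at each point of $\Delta$ all factors but one are regular. Hence $\varphi_i$ satisfies \eqref{eq:local}. Also $\varphi_i(\infty)=1$. In particular, $\cE$ is trivial on both closed fibres.

The trivial torsor on $\PP^1$ has automorphism group $\wt G$ and has no infinitesimal deformations, since $H^1(\PP^1,\cO_{\PP^1})=0$. In other words, the classifying stack of $\wt G$ is an open substack of the stack of $\wt G$-torsors on $\PP^1$. As $\cO$ is semilocal, it follows that $\cE$ is the pullback of a torsor over $\Spec\cO$. Therefore the section $1$ over $s=\infty$ extends to a unique global section $\varphi$. By uniqueness on the fibres, $\varphi$ specializes to $\varphi_0$ and $\varphi_1$.

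By \eqref{eq:local}, the quotient of $f\circ\varphi$ by $N_{B/\cO}\,f\lambda\bigl(\frac{s-a}{s-b}\bigr)$ extends to a morphism $\PP^1_\cO\to D$. Such a morphism is constant, and its value at $\infty$ is $1$. Since $a/b=c$, the element $h=\varphi(0)$ has the required properties.
\end{proof}

\subsection{A norm principle in series $D$}

Let $G$ be simply connected of type $D_n$, $n\ge 4$, over an arbitrary field $k$. We say that a finite extension $F/k$ is \emph{orthogonal} for $G$ if $G_F$ is not trialitarian. This is no restriction if $n>4$. If $n=4$, the action of $\Gamma_k$ on the three outer nodes of the Dynkin diagram defines a cubic \'etale algebra $L$, the center of the trialitarian algebra of $G$ (see \cite[Chapter X]{KMRT}). Then $F$ is orthogonal if and only if there is a $k$-homomorphism $L\to F$.

\begin{theorem}\label{th:norm}
Let $G$ be simply connected of type $D_n$ over $k$, let $T$ be a maximal $k$-torus of $G$, and let $F/k$ be orthogonal for $G$. If $t\in T(F)$ is $R$-trivial in $G(F)$, then $N_{F/k}(t)$ is $R$-trivial in $G(k)$.
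\end{theorem}

\begin{proof}
Choose coordinates in which the coroot lattice is
\[
Q^\vee=\Bigl\{\sum_j n_je_j\in\ZZ^n\;\Big|\;\sum_j n_j\text{ is even}\Bigr\}
\]
and $\Gamma_F$ fixes the node of the fundamental coweight $e_1$. The class of $e_1$ defines a central subgroup $\bmu_2\subset G_F$. Let $G^+=(G_F\times\Gm)/\bmu_2$ be the corresponding Clifford group.

Composing with the norm of the center $Z$ of $G$, we get a homomorphism $\Res_{F/k}\bmu_2\to\Res_{F/k}Z_F\to Z$. Use it to form the $k$-group
\[
\wt G=(G\times\Res_{F/k}\Gm)/\Res_{F/k}\bmu_2.
\]
Then $G$ is a normal subgroup of $\wt G$, and the quotient map $f\colon\wt G\to D=\wt G/G$ takes values in a torus. The canonical direct factor $\Gm$ of $(\Res_{F/k}\Gm)_F$ gives a homomorphism $\iota\colon G^+\to\wt G_F$ that is the identity on $G_F$. Let $\wt T\subset\wt G$ be the image of $T\times\Res_{F/k}\Gm$.

Choose $t_0\in T(F)$ such that $t_0$ and $tt_0$ are regular. As $t$ is $R$-trivial, there is $\gamma\in G(\cO_F)$ with $\gamma(0)=t_0$ and $\gamma(1)=tt_0$. Then $\gamma$ is regular semisimple over all of $\Spec\cO_F$, so it lies in a unique maximal torus $S$ of $G^+$ over $\cO_F$. For $u=0$ and $u=1$, the torus $\iota(S)$ specializes into $\wt T_F$.

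The lattice $X_*(S)=(Q^\vee\oplus\ZZ)+\ZZ(e_1,\frac12)$ is generated by the $2n+1$ elements
\[
\lambda_j^\pm=(\pm e_j,\tfrac12)\quad(j=1,\ldots,n)\quad\text{and}\quad\zeta=(0,1).
\]
The relations $\lambda_j^++\lambda_j^-=\zeta$ form a basis of the module of relations among them. The fundamental group of $\Spec\cO_F$ acts on the $e_j$ by signed permutations, so it permutes these generators and also these relations. This yields an exact sequence of $\cO_F$-tori
\[
1\longrightarrow\Res_{B'/\cO_F}\Gm\longrightarrow\Res_{B/\cO_F}\Gm\longrightarrow S\longrightarrow 1,
\]
where $B'$ and $B$ are \'etale of degrees $n$ and $2n+1$. The surjection has the form $c\mapsto N_{B/\cO_F}\lambda(c)$ for a cocharacter $\lambda$ of $S_B$. Since $B'$ is semilocal, its Picard group is trivial. Hence $\gamma=N_{B/\cO_F}\lambda(c)$ for some $c\in B^\times$.

Now regard $B$ as an \'etale $\cO_k$-algebra and apply Lemma \ref{lm:hecke} to $\iota\lambda$ and $c$. The resulting element $h$ satisfies $f(h)=N_{\cO_F/\cO_k}f(\gamma)=1$, so $h\in G(\cO_k)$. Moreover, $h(0)=N_{F/k}(t_0)$ and $h(1)=N_{F/k}(t)N_{F/k}(t_0)$. Thus $h\,h(0)^{-1}$ joins $1$ to $N_{F/k}(t)$.
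\end{proof}

\begin{corollary}\label{cor:cubic}
Let $G$ and $F$ be as in Theorem \ref{th:norm}. Then the kernel of $G(k)/R\to G(F)/R$ has exponent dividing $[F:k]$. In particular, if $G$ is trialitarian, then the kernel of $G(k)/R\to G(L)/R$ has exponent dividing $3$.
\end{corollary}

\begin{proof}
Represent a class in the kernel by an element $t$ of a maximal $k$-torus. Then $N_{F/k}(t)=t^{[F:k]}$.
\end{proof}

\subsection{Fields of dimension two}

The first assertion below concerns classical groups and is known (see \cite{G19}). We include it because it comes with the same proof and will be needed for $D_6$.

\begin{theorem}\label{th:D4}
Let $G$ be simply connected of type $D_n$ over a field $k$ with $\cd k\le 2$. If $G$ is not trialitarian, then $G(k)/R=1$. If $G$ is trialitarian, then $G(k)/R$ has exponent dividing $3$.
\end{theorem}

\begin{proof}
In the first case every finite extension is orthogonal. By Corollaries \ref{cor:local} and \ref{cor:cubic}, each class has finite order prime to $p$, for every prime $p$, so it is trivial. In the second case we have $G(L)/R=1$ by the first case, and Corollary \ref{cor:cubic} applies.
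\end{proof}

\section{Reduction from $E_7$ to $D_4$}\label{s:E7}

Throughout this section, $\cd k\le 2$ and $G$ is simply connected of type $E_7$, with Lie algebra $\cL$ and Killing form $\kappa$. The nodes of the Dynkin diagram are numbered as in Bourbaki. The Tits algebra $A$ of the $56$-dimensional representation has exponent dividing $2$ and index dividing $8$.

\subsection{Existence of a $\ZZ_2$-grading}

Over any field of dimension at most $2$, a group of type $E_7$ whose Tits algebra has index at most $2$ has trivial $H^1$ (see \cite{G01,G19}). It is therefore determined by its Tits algebra, and is either split or of Tits index $E_{7,4}^9$. In both cases the nodes $1$ and $4$ are distinguished \cite{Ti}.

By a \emph{root element} we mean an element of the Lie algebra that is conjugate to a root vector over an algebraic closure. By the Bruhat decomposition, two root elements $v$ and $w$ are simultaneously conjugate to root vectors. So they generate a root subalgebra $\mathfrak{sl}_2$ if $\kappa(v,w)\ne 0$, and otherwise they lie in the nilradical of a Borel subalgebra.

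\begin{lemma}\label{lm:A1}
The group $G$ contains a $k$-subgroup $M_0$ that is conjugate to a root subgroup $\mathrm{SL}_2$ over an algebraic closure.
\end{lemma}

\begin{proof}
Division algebras of exponent $2$ and degree $4$ or $8$ have quadratic subfields, by theorems of Albert and Rowen (see \cite[16.1]{KMRT} and \cite{Row}). Hence there is an extension $K/k$ of degree at most $2$ with $\ind A_K\le 4$. We claim that the node $1$ is distinguished for $G_K$.

We may assume that $\ind A_K=4$. Let $K'/K$ be a quadratic extension, with conjugation $\tau$, such that $\ind A_{K'}=2$. Then $G_{K'}$ has a maximal parabolic subgroup attached to the node $4$. The center $W$ of the nilradical of its Lie algebra has dimension $3$, and all nonzero elements of $W$ are root elements. Consider the hermitian form $\kappa(v,\tau w)$ on $W$. If it is nondegenerate, its trace form is a neighbor of a $3$-fold Pfister form, which is hyperbolic because $\cd K\le 2$. So in any case there is $0\ne v\in W$ with $\kappa(v,\tau v)=0$. The span of $v$ and $\tau v$ is defined over $K$ and consists of nilpotent elements. Hence $G_K$ is isotropic.

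By the tables in \cite{Ti}, if the node $1$ is not distinguished, then the node $6$ or $7$ is. The corresponding $\ZZ$-gradings on the $56$-dimensional module have a component of dimension $2$ or $1$, respectively. This would force $\ind A_K\le 2$, so the claim follows.

Thus $\cL_K$ contains a root element, and its $G(K)$-orbit is dense in the variety of root elements. If $K=k$, choose two root elements that are not orthogonal. Otherwise, choose a root element of $\cL_K$ that is not orthogonal to its conjugate over $k$. This is possible because $G(K)$ is dense in $\Res_{K/k}G_K$. In both cases, the two elements generate a subalgebra defined over $k$, which is the Lie algebra of the required $M_0$.
\end{proof}

Let $\theta$ be the nontrivial central element of $M_0$. It defines a $\ZZ_2$-grading on $\cL$. Its centralizer $H$ is connected of type $A_1+D_6$, has $M_0$ as its factor of type $A_1$, and satisfies $\pi_1(H)=\ZZ_2$. The group $M_0$ is an affine quadric with a rational point, so $M_0(k)/R=1$. By Theorem \ref{th:D4} and Proposition \ref{pr:cyclic},
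\begin{equation}\label{eq:H}
H(k)/R=1.
\end{equation}

\subsection{Two involutions in general position}

For the moment we work over an algebraic closure. The root of $M_0$ lies in the first summand of a subsystem of type $D_4+3A_1$. Let $M\cong\mathrm{Spin}_8$ be the subgroup of this summand. The centralizer of $\theta$ in $M$ is $\mathrm{SL}_2^4/\bmu_2$, with $\bmu_2$ embedded diagonally. So $\theta$ acts on $M$ as a Chevalley involution, and inverts a maximal torus $S$ of $M$. The symmetric pair $(E_7,A_1+D_6)$ has rank $4$, so $S$ is a maximal $\theta$-split torus of $G$. The derived group of its centralizer is the subgroup of type $3A_1$, and $M$ is the connected centralizer of the latter.

The $H$-conjugates of $S$ are dense in the variety of elements $x=g\theta g^{-1}\theta$, $g\in G$ (see \cite{Ri}). Therefore, for $g$ in a dense open subset of $G$, the following holds after we replace $M$ and $S$ by $H$-conjugates. The element $x$ lies in $S$ and has the same connected centralizer as $S$. In particular, $M$ is determined by $x$, and $M$ still contains $M_0$. Writing $x=y^2$ with $y\in S$, we get $g\theta g^{-1}=y\theta y^{-1}$. So $\theta$ and $g\theta g^{-1}$ are conjugate in $M$.

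\begin{theorem}\label{th:E7}
Let $G$ be simply connected of type $E_7$ over a field $k$ with $\cd k\le 2$. Then every class in $G(k)/R$ meets a simply connected $k$-subgroup of type $D_4$. Consequently, $G(k)/R$ has exponent dividing $3$.
\end{theorem}

\begin{proof}
Represent the class by an element $g$ of the open subset above. The subgroup $M$ is defined over $k$, since it is determined by $x\in G(k)$. The variety
\[
Y=\{m\in M\;|\;m\theta m^{-1}=g\theta g^{-1}\}
\]
is a torsor under the centralizer $C$ of $\theta$ in $M$. We have $C=(M_0\times M_1)/\bmu_2$, where $M_1$ is simply connected of type $3A_1$ and $\bmu_2$ projects isomorphically onto the center of $M_0$. Hence the connecting map $H^1(k,C)\to H^2(k,\bmu_2)$ factors through $H^1(k,M_0/\bmu_2)$.

The image of $Y$ in this last set is the torsor of isomorphisms $M_0\to gM_0g^{-1}$. It has a rational point, namely conjugation by $g$. So $Y$ comes from $H^1(k,M_0\times M_1)$. This set is trivial, because reduced norms of quaternion algebras are surjective over all finite extensions of $k$. Thus there is $m\in Y(k)$. Then $m^{-1}g\in H(k)$, so $g$ and $m$ are $R$-equivalent by \eqref{eq:H}. The last assertion follows from Theorem \ref{th:D4}.
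\end{proof}

\begin{corollary}
Let $G$ be simply connected of type $D_4$ or $E_7$ over a field $k$ with $\cd k\le 2$ and $\cd_3 k\le 1$. Then $G(k)/R=1$.
\end{corollary}

\begin{proof}
For any torus $T$, we have $T(k)/R\cong H^1(k,S)$ for a suitable torus $S$ \cite{CTS}. This group has finite exponent, and it is $3$-divisible if $\cd_3k\le 1$. So its exponent is prime to $3$. Since every class in $G(k)/R$ meets a torus, Theorems \ref{th:D4} and \ref{th:E7} give the result.
\end{proof}

\begin{remark}
By Corollary \ref{cor:local}, the conclusion of Theorem \ref{th:norm} for all finite extensions and all types would give $G(k)/R=1$ over every field of dimension at most $2$. Our proof uses a presentation of $X_*(S)$ by two permutation lattices, which we have only when triality is absent over $F$. This is why the prime $3$ remains.
\end{remark}

\end{document}
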